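\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\U}{\mathcal{U}}
\newtheorem{theorem}{Theorem}
\newtheorem{condition}{Condition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\title{Nonlinear stability of plane gravitational waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that plane gravitational waves are nonlinearly stable solutions of the Einstein vacuum equations. The perturbation has no symmetry, and the curvature of the wave may be arbitrarily large. A plane wave has no Cauchy hypersurface, so we give data on a hyperboloid inside the future light cone of a point. If the profile decays and the wave does not refocus this cone, then small perturbations are future causally geodesically complete, and decaying ones converge to the wave. If the cone is refocused, we prove stability up to any retarded time before the focal plane, which is a Cauchy horizon. The proof rests on a null structure in the linearized Bianchi equations which survives commutation with a suitable connection.
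\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns plane wave solutions of the Einstein vacuum equations $\Ric(g)=0$ in $3+1$ dimensions. These are the metrics
\begin{equation}\label{eq:wave}
\bar g=-du\,dv+|dx|^2+\langle H(u)x,x\rangle\,du^2,\qquad (u,v,x)\in\R\times\R\times\R^2,
\end{equation}
where the profile $H$ is a smooth function with values in the symmetric trace-free $2\times2$ matrices. When $H$ has compact support, $\bar g$ is a \emph{sandwich wave}: an infinite slab of curvature which moves through flat space at the speed of light. We ask whether small perturbations of such a wave stay small.

The stability theory of the vacuum equations near flat space relies on dispersion. Minkowski space was shown to be stable by Friedrich \cite{Fr86} for hyperboloidal data and by Christodoulou--Klainerman \cite{CK} for asymptotically flat data. Lindblad--Rodnianski \cite{LR} gave a proof based on the weak null condition, and Luk--Oh \cite{LO} extended it to large solutions which decay to Minkowski space. The interior of a flat light cone, foliated by hyperboloids, is the Milne spacetime. Its stability was proved by Andersson--Moncrief \cite{AM} for compact quotients and by Wang--Yuan \cite{WY} without a quotient. Plane waves fall outside these results, because their curvature does not decay along the hyperplanes $\{u=\text{const}\}$.

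For other nonlinear wave equations, the stability of plane waves has been studied by Abbrescia--Wong \cite{AW} and Liu--Zhou \cite{LZ}, who treat the membrane equation, and by Anderson--Zbarsky \cite{AZ}, who treat semilinear systems with the null condition. The last work shows that the null condition alone is not enough. Depending on which null forms it excites, a plane wave can be stable or can amplify linear perturbations like $e^{c\sqrt t}$. Anderson and Zbarsky point to systems with the weak null condition as a further problem, and the Einstein equations are the main example of such a system. For these equations, linear perturbations of \eqref{eq:wave} have been analyzed (see \cite{Ha}), and collisions of plane or almost plane waves are known to produce singularities \cite{KP,Yu}. We know of no earlier nonlinear stability theorem without symmetry for a nonflat plane gravitational wave.

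The problem has to be posed with some care. Penrose \cite{Pe} showed that a plane wave acts as a lens which refocuses light cones, and that as a result it has no Cauchy hypersurface. We therefore work inside the future light cone of a point $p$, as \cite{AZ} in effect do by perturbing in a ball. We give data on the hyperboloid at proper time $1$ from $p$. If the cone is not refocused, this hyperboloid determines its entire future. Otherwise its domain of dependence ends at the focal plane.

\begin{theorem}[Rough Version of Main Results]
Let $\bar g$ be a plane gravitational wave and let $p$ be a point. If the profile decays and the future light cone of $p$ is not refocused, even at infinity, then every small perturbation of the hyperboloidal data has a future complete development which stays close to $\bar g$. Decaying perturbations converge to $\bar g$. For an arbitrary profile, stability under decaying perturbations holds in $\{u\le U\}$ for every $U$ before the focal plane.
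\end{theorem}

We now describe the proof. We use the geodesic gauge, in which the equations form a symmetric hyperbolic system for a frame, the connection and the Weyl tensor. This reduction is due to Friedrich \cite{Fr96}, and the geodesic gauge is also the one used in \cite{WY}. Let $\tau$ be the proper time from $p$ and let $T=\log\tau$. When $H=0$, the rescaled Weyl perturbation $w$ satisfies to leading order
\[
\partial_Tw+w+i\curl w=0
\]
on hyperbolic space, so it decays like $\tau^{-1}$. A plane wave adds large linear terms, concentrated on a shell which moves to infinity at the speed of light. A unit ball of the hyperboloid meets this shell in a set of transverse size $\sqrt v$, which is the size of the interaction region found in \cite{AZ}. At this scale the new terms are bounded, but they do not decay. Gr\"onwall's inequality would then lose a large power of $\tau$. Three observations remove this loss.

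First, four of the five components of $w$ cross the shell, and they are controlled by a ghost weight, an idea of Alinhac \cite{Al}. The fifth travels with the wave. Its coupling to itself has three contributions, and these cancel exactly.

Second, this structure has to survive differentiation. Commuting with the Levi-Civita connection of the background hyperboloids does not visibly preserve it. We commute instead with a connection that has the frame of the plane wave and the connection coefficients of flat space. Its torsion cancels the dangerous commutator.

Third, the frame and the connection do not decay in the geodesic gauge, and they feed back into $w$ through the curvature of the wave. However, each timelike geodesic crosses the shell only once. We express this by a pair of weights for which the coupled system has a decreasing energy.

Sections~\ref{sec:notation} and \ref{sec:main} contain the notation and the precise statements. The reduced equations are derived in Section~\ref{sec:reduction}. Sections~\ref{sec:geometry} through \ref{sec:nonlinear} prove global stability, and Section~\ref{sec:focus} treats focusing waves. Section~\ref{sec:data} constructs data to which the theorems apply. Section~\ref{sec:related} lists problems that remain open.

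\section{Notation and Coordinate Systems}\label{sec:notation}
We take $p$ to be the origin. This is no restriction, since the isometries of $\bar g$ act transitively on each level set of $u$, and a translation of $u$ only translates the profile. Let $E(u)$ be the Jacobi matrix
\[
\ddot E=HE,\qquad E(0)=0,\qquad \dot E(0)=I.
\]
Let $u_f\in(0,\infty]$ be the first positive zero of $\det E$. If it is finite, $\{u=u_f\}$ is the \emph{focal plane}. For $0<u<u_f$, the substitution $x=Ey$, $v=V+\langle\dot Ey,Ey\rangle$ gives $\bar g=-du\,dV+|E\,dy|^2$. The part of the chronological future of $p$ with $u<u_f$ is $\{V>0\}$. There we set
\[
u=\tau e^{\zeta},\qquad V=\tau e^{-\zeta},\qquad T=\log\tau,\qquad s=T+\zeta=\log u,\qquad P=E/u,
\]
and we obtain
\begin{equation}\label{eq:bg}
\bar g=-d\tau^2+\tau^2\bar\gamma,\qquad \bar\gamma=d\zeta^2+e^{2\zeta}|P\,dy|^2 .
\end{equation}
The curves on which $(\zeta,y)$ is constant are the timelike geodesics from $p$. The future domain of dependence of $\{\tau=1\}$ is $\{\tau\ge1,\ u<u_f\}$. Points with $u\ge u_f$ are excluded because the null lines generated by $\partial_v$ through them never meet $\{\tau=1\}$. We write $(\bar\gamma_0,\bar k_0)$ for the data induced on $\{\tau=1\}$.

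Let $\Sigma=\R_\zeta\times\R_y^2$, with the hyperbolic metric $h=d\zeta^2+e^{2\zeta}|dy|^2$. We denote its distance by $d$, its volume form by $d\mu$, and the unit ball about $o\in\Sigma$ by $B_o$. Sobolev norms are taken with respect to $h$. We fix an integer $N\ge3$ and a number $\delta\in(0,1)$, and we define
\[
\|Z\|_{m,o}^2=\sum_{k\le m}\int e^{-2\delta d(o,\cdot)}|\nabla_h^kZ|^2\,d\mu .
\]

Repeated indices are summed, with $i,j,l\in\{1,2,3\}$ and $\alpha,\beta\in\{2,3\}$. The components of $y$ carry the indices $2,3$. A prime denotes $d/ds$. The matrix $\sigma=u\dot EE^{-1}$ is symmetric, and $S=\sigma-I$ satisfies
\begin{equation}\label{eq:riccati}
P'=SP,\qquad S'=-S-S^2+u^2H .
\end{equation}
We also regard $S$ and $H$ as $3\times3$ matrices with vanishing first row and column. The fields
\[
X_1=\partial_\zeta,\qquad X_\alpha=e^{-\zeta}(P^{-1})_{\beta\alpha}\partial_{y^\beta}
\]
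are $\bar\gamma$-orthonormal, and
\begin{equation}\label{eq:brackets}
[\partial_T,X_i]=-S_{ij}X_j,\qquad [X_1,X_\alpha]=-\sigma_{\alpha\beta}X_\beta,\qquad [X_2,X_3]=0.
\end{equation}
The Levi-Civita connection of $\bar\gamma$ is $\nabla_{X_l}X_i=(\bar G_l)_{ij}X_j$, where $\bar G_1=0$ and the only nonzero entries of $\bar G_\alpha$ are $(\bar G_\alpha)_{1\beta}=-(\bar G_\alpha)_{\beta1}=\sigma_{\alpha\beta}$.

Let $\mathcal M$ be the space of complex symmetric trace-free $3\times 3$ matrices with its usual Hermitian product. We write $Z^\circ$ for the symmetric trace-free part of a matrix $Z$. With $e_l$ the standard basis of $\R^3$, let $J_l$ be the matrix of the cross product $e_l\times\cdot\,$, and put
\[
\A^lZ=\tfrac i2[J_l,Z],\qquad Z\in\mathcal M .
\]
Constants $C$ may depend on $H$, $N$ and $\delta$, but never on $o$, $T$ or the size of the data.

\section{Main Theorems}\label{sec:main}
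The global theorem holds under the following assumption.

\begin{condition}\label{cond}
\emph{(i)} For some $b\in(0,1)$ and all $k\ge0$, we have $|(u\partial_u)^k(u^2H)|\le C_ku^{-b}$ for $u\ge1$.\\
\emph{(ii)} We have $u_f=\infty$, and $\lim_{u\to\infty}E(u)/u$ is invertible.
\end{condition}

Part (i) holds for every sandwich wave, and it implies that the limit in (ii) exists. Part (ii) says that the cone of $p$ is not refocused, even at infinity. For a sandwich wave, Sturm theory shows that (ii) holds when the $u$ coordinate of the vertex lies above a threshold, and that $u_f<\infty$ when it lies below. Thus (ii) excludes only the borderline position and those for which the background itself has a Cauchy horizon.

The condition puts no bound on the curvature. Indeed, let $\hat\sigma\in C_c^\infty(\R)$ be symmetric and trace-free with $\int|\hat\sigma|^2ds<2$. The solution of $\theta'=\theta-\frac12\theta^2-|\hat\sigma|^2$ which equals $2$ near $s=-\infty$ stays positive and returns to $2$ exponentially. Then $\sigma=\hat\sigma+\frac12\theta I$ defines through \eqref{eq:riccati} a sandwich wave supported in $\{u>0\}$ which satisfies Condition~\ref{cond}. Its dimensionless curvature $u^2H=\hat\sigma'+(\theta-1)\hat\sigma$ can be as large as we like.

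For a metric $g=-d\tau^2+\tau^2\gamma(\tau)$, let $k$ be the second fundamental form of the level sets of $\tau$, and let $\mathsf E$ and $\mathsf B$ be the electric and magnetic parts of the Weyl tensor. We use the dimensionless $(1,1)$-tensors
\[
K=\tau k,\qquad W=\tau^2(\mathsf E+i\mathsf B),
\]
and we denote their background values by $\bar K$ and $\bar W$. We measure data $(\gamma_0,k_0)$ by
\[
\mathcal D(o)=\|\gamma_0-\bar\gamma_0\|_{N+2,o}+\|k_0-\bar k_0\|_{N+1,o}.
\]

\begin{theorem}\label{thm:main}
Assume Condition~\ref{cond}, and let $N\ge3$ and $0<\delta<1$. There are $\epsilon_0,a,C>0$ with the following property. Let $(\gamma_0,k_0)$ be a smooth solution of the vacuum constraint equations on $\Sigma$ with $\sup_o\mathcal D(o)\le\epsilon_0$. Then its maximal future development is a metric $g=-d\tau^2+\tau^2\gamma(\tau)$ on $[1,\infty)\times\Sigma$, and it is future causally geodesically complete. For all $\tau\ge1$ and $o\in\Sigma$, with $u=\tau e^{\zeta(o)}$, we have
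\begin{align}
\|\gamma-\bar\gamma\|_{H^N(B_o)}&\le C\mathcal D(o),\label{eq:main1}\\
\|K-\bar K\|_{H^N(B_o)}+\|W-\bar W\|_{H^N(B_o)}&\le C\mathcal D(o)\big(\tau^{-a}+\min\{u,u^{-1}\}^{a}\big).\label{eq:main2}
\end{align}
As $\tau\to\infty$, the metric $\gamma(\tau)$ converges in $H^N_{\rm loc}$ to a complete metric of constant curvature $-1$.
\end{theorem}

The theorem applies in particular to all data which are small in the unweighted space $H^{N+2}\times H^{N+1}$. Its last assertion says that each observer sees flat space once the wave has passed. To obtain convergence along the wave as well, we assume that for some $\eta>0$,
\begin{equation}\label{eq:decay}
\mathcal D(o)\le\epsilon\min\{1,e^{\eta\zeta(o)}\}\qquad\text{for all }o\in\Sigma.
\end{equation}

\begin{corollary}\label{cor:decay}
In Theorem~\ref{thm:main}, assume \eqref{eq:decay} with $\epsilon\le\epsilon_0$. Then, everywhere in the development,
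\[
|\gamma-\bar\gamma|\le C\epsilon\,(u/V)^{\eta/2},\qquad |K-\bar K|+|W-\bar W|\le C\epsilon\,\tau^{-\min\{a,\eta\}} .
\]
\end{corollary}

Note that $\bar W$ depends only on $u$, so the perturbation decays while the wave does not. Any exponential decay of the data on the hyperboloid is enough for \eqref{eq:decay}. Suppose that the perturbation and its derivatives up to order $N+2$ are bounded by $\epsilon e^{-\vartheta d(o_0,\cdot)}$, where $0<\vartheta<1$ and $\zeta(o_0)=0$. Take $\eta=\vartheta/4$ and $\delta=1-\eta$. Since $\delta+\vartheta-2\eta>1$ and balls of radius $r$ have volume $O(e^{2r})$, the triangle inequality gives $\mathcal D(o)\le C\epsilon e^{-\eta d(o_0,o)}$.

Our second result needs no assumption on the profile. The region it covers is not compact, since it contains the rays of the wave up to $v=\infty$.

\begin{theorem}\label{thm:focus}
Let $H$ be any smooth profile, and let $0<U<U'<u_f$ and $\eta>0$. There are $\epsilon_0,a,C>0$ with the following property. Let $(\gamma_0,k_0)$ be smooth vacuum data on $\Sigma\cap\{e^\zeta<U'\}$, and compute $\mathcal D$ by integrating over this set. If \eqref{eq:decay} holds with $\epsilon\le\epsilon_0$, then the development contains the region $\{\tau\ge1,\ u\le U\}$, with $g=-d\tau^2+\tau^2\gamma$. The estimates of Corollary~\ref{cor:decay} hold in this region.
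\end{theorem}

Proposition~\ref{prop:data} shows that the constraints have many solutions in these classes.

\section{Reduction}\label{sec:reduction}
Let $g=-d\tau^2+\tau^2\gamma$ be a vacuum metric. Let $f_i$ be a $\gamma$-orthonormal frame such that the fields $\mathsf e_i=\tau^{-1}f_i$ are parallel along $\mathsf e_0=\partial_\tau$. We identify $K$ and $W$ with their matrices in this frame, and we put $(G_l)_{ij}=\gamma(\nabla_{f_l}f_i,f_j)$. Our conventions are
\[
k_{ij}=g(\nabla_{\mathsf e_i}\mathsf e_0,\mathsf e_j),\qquad \mathsf E_{ij}=g(R(\mathsf e_i,\mathsf e_0)\mathsf e_0,\mathsf e_j),\qquad \epsilon_{jlm}\mathsf B_{im}=g(R(\mathsf e_0,\mathsf e_i)\mathsf e_j,\mathsf e_l).
\]
Since $\nabla_{\mathsf e_0}\mathsf e_\mu=0$, we have
\[
[\mathsf e_0,\mathsf e_i]=-k_{ij}\mathsf e_j,\qquad R(\mathsf e_0,\mathsf e_i)\mathsf e_\mu=\nabla_{\mathsf e_0}\nabla_{\mathsf e_i}\mathsf e_\mu+k_{ij}\nabla_{\mathsf e_j}\mathsf e_\mu.
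\]
The Bianchi equations for a geodesic, irrotational congruence (see \cite{MB}) are
\[
(\partial_\tau+i\curl)(\mathsf E+i\mathsf B)=-2(\tr k)(\mathsf E+i\mathsf B)+3\big(k(\mathsf E+i\mathsf B)\big)^\circ,
\]
where $(\curl Z)_{ij}$ is the symmetric part of $\epsilon_{ilm}\nabla_lZ_{mj}$. After rescaling, these identities become
\begin{equation}\label{eq:reduced}
\begin{aligned}
\partial_Tf_i&=(I-K)_{ij}f_j,\\
\partial_TG_i&=(I-K)_{ij}G_j-(\im W)_{ij}J_j,\\
\partial_TK&=K-K^2-\re W,\\
\partial_TW+\A^l\big(f_lW-[G_l,W]\big)&=2(1-\tr K)W+3(KW)^\circ .
\end{aligned}
\end{equation}
Here $K$ is real symmetric, each $G_i$ is real antisymmetric, and $W\in\mathcal M$. By Lemma~\ref{lem:algebra} below, the system is symmetric hyperbolic, and every hypersurface which is spacelike for $g$ is spacelike for it.

Vacuum data determine data for \eqref{eq:reduced}. We obtain $f_i$ from $X_i$ by the Gram--Schmidt process for $\gamma_0$. This fixes $G$ and $K$, and the Gauss--Codazzi equations give
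\begin{equation}\label{eq:gauss}
W=\Ric(\gamma)+(\tr K)K-K^2+i\curl K .
\end{equation}
Conversely, a solution of \eqref{eq:reduced} in which $f$ is a frame defines a metric $g=-d\tau^2+\tau^2\gamma$, with $f$ orthonormal for $\gamma$. We call the solution \emph{geometric} if $g$ is vacuum and $K,G,W$ are the quantities defined above.

\begin{lemma}\label{lem:geometric}
Consider a smooth solution of \eqref{eq:reduced} on a relatively open set $\Omega\subset\{T\ge0\}$, with $f$ a frame, whose values on $\Omega\cap\{T=0\}$ come from vacuum data. Suppose that some smooth function $F$ on $\Omega$ has compact sublevel sets, timelike gradient, and $\partial_TF>0$. Then the solution is geometric, and $\Omega$ is a future development of the data.
\end{lemma}
\begin{proof}
Let $\mathcal O$ be the set of points near which the solution is geometric. The local existence theorem \cite{CB} and local uniqueness for \eqref{eq:reduced} show that $\mathcal O$ contains $\Omega\cap\{T=0\}$. If $\mathcal O\ne\Omega$, let $q$ minimize $F$ on $\Omega\setminus\mathcal O$. Near $q$, the metric is vacuum on the past side of the spacelike hypersurface $\{F=F(q)\}$. By local existence and geometric uniqueness \cite{CB}, it has a smooth vacuum extension across this hypersurface. We continue the geodesics $\partial_\tau$ and the parallel frame into the extension. This gives a geometric solution of \eqref{eq:reduced} near $q$ which agrees with ours on the past side. By uniqueness the two agree near $q$, a contradiction. Finally, $F$ decreases along a past inextendible causal curve. Such a curve stays in a compact set, so it reaches $\{T=0\}$.
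\end{proof}

By \eqref{eq:brackets}, the plane wave is the solution $f=X$, $G=\bar G$, $K=\bar K=I+S$, $W=\bar W(s)$. Comparing \eqref{eq:riccati} with \eqref{eq:reduced} shows that $\re\bar W=-u^2H$ and that $\im\bar W$ is a constant linear function of $u^2H$. We fix
\[
c=1-\delta,\qquad a=\tfrac18\min\{b,c\},\qquad \chi=\cosh^{-2}(as).
\]

\begin{lemma}\label{lem:background}
Under Condition~\ref{cond}, for all $k\ge0$,
\begin{equation}\label{eq:coeff}
|\partial_s^kS|+|\partial_s^k\bar W|\le C_k\chi .
\end{equation}
\end{lemma}
\begin{proof}
Near $u=0$, the matrix $P$ is smooth in $u$ with $P(0)=I$, so $S=u\dot PP^{-1}$ and its $s$ derivatives are $O(u)$. Since $\int_0^\infty u|H|\,du<\infty$, Gr\"onwall's inequality gives $|E|\le Cu$. Hence $\dot E$ and $P$ both equal $P_\infty+O(u^{-b})$ as $u\to\infty$, for some matrix $P_\infty$. This matrix is invertible by (ii), so $S=\dot EP^{-1}-I=O(u^{-b})$. The higher derivatives follow from \eqref{eq:riccati} and (i).
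\end{proof}

Because $P'=SP$, the bound \eqref{eq:coeff} implies that $P$ and $P^{-1}$ are bounded together with all their $s$ derivatives. Sobolev norms defined with the frame $X$ are therefore equivalent to those of $h$, uniformly in $T$.

We now write
\[
f_i=X_i+\varphi_{ij}X_j,\qquad G=\bar G+\xi,\qquad K=\bar K+\kappa,\qquad W=\bar W+w,
\]
and we set $\psi=(\varphi,\xi)$ and $\U=(\psi,\kappa,w)$. Subtracting the background from \eqref{eq:reduced} gives
\begin{equation}\label{eq:pert}
\begin{aligned}
\partial_T\varphi&=[\varphi,S]-\kappa+\mathcal N_\varphi,\\
\partial_T\xi_i&=-S_{ij}\xi_j-\kappa_{ij}\bar G_j-(\im w)_{ij}J_j+(\mathcal N_\xi)_i,\\
\partial_T\kappa+\kappa&=-S\kappa-\kappa S-\re w+\mathcal N_\kappa,\\
\mathcal Lw&=-\A^l\big(\varphi_{l1}\bar W'-[\xi_l,\bar W]\big)-2(\tr\kappa)\bar W+3(\kappa\bar W)^\circ+\mathcal N_w .
\end{aligned}
\end{equation}
The linear operator in the last equation is
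\[
\mathcal Lw=\partial_Tw+w+\A^l\big(X_lw-[\bar G_l,w]\big)+2(\tr S)w-3(Sw)^\circ,
\]
and the nonlinear terms are
\begin{equation}\label{eq:nonlinear}
\begin{gathered}
\mathcal N_\varphi=-\kappa\varphi,\qquad(\mathcal N_\xi)_i=-\kappa_{ij}\xi_j,\qquad\mathcal N_\kappa=-\kappa^2,\\
\mathcal N_w=-\varphi_{lj}\A^lX_jw+\A^l[\xi_l,w]-2(\tr\kappa)w+3(\kappa w)^\circ .
\end{gathered}
\end{equation}
Our estimates for \eqref{eq:pert} use only \eqref{eq:coeff}, the relation $P'=SP$, and the fact that $S$ is symmetric with vanishing first row. They use neither the constraints nor the equations satisfied by the background.

\section{Geometry of the Interaction}\label{sec:geometry}
We first isolate the component of $w$ which travels with the wave. Let $\m=(e_2-ie_3)/\sqrt2$, with complex conjugate $\m^*$. Let $\Pi$ be the orthogonal projection of $\mathcal M$ onto the span of $\m\otimes\m$, and let $\Pi^\perp=I-\Pi$. On $\mathcal M$-valued tensors, $\Pi$ and $\A^l$ act on the factor $\mathcal M$ only. We say that an endomorphism $\mathbf N$ is \emph{null} if $\Pi\mathbf N\Pi=0$. In that case,
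\begin{equation}\label{eq:null}
|\langle\mathbf NZ,Z\rangle|\le2|\mathbf N|\,|Z|\,|\Pi^\perp Z| .
\end{equation}

Let $G^0_l$ be the constant matrices obtained from $\bar G_l$ by setting $\sigma=I$. We define a connection $D$ on each slice by $D_{X_l}X_i=(G^0_l)_{ij}X_j$, that is,
\[
D_1X_i=0,\qquad D_\alpha X_1=X_\alpha,\qquad D_\alpha X_\beta=-\delta_{\alpha\beta}X_1 .
\]
All unknowns are regarded as tensors through their components in the frame $X$, and $\partial_T$ acts on these components. The connection $D$ preserves $\bar\gamma$ and the orientation, so $\A$ is $D$-parallel. Moreover, for a vector field $Y$ we have
\begin{equation}\label{eq:div}
D_lY^l=X_l(Y^l)+2Y^1=\operatorname{div}_\mu Y,
\end{equation}
because the coefficients of $X_\alpha$ do not depend on $y$.

\begin{lemma}\label{lem:algebra}
The matrices $\A^l$ are Hermitian, and $\nu_l\A^l$ has norm $|\nu|$ for $\nu\in\R^3$. We have
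\[
\tfrac12\Pi^\perp\le I+\A^1\le2\Pi^\perp,
\]
and $I+\A^1$, $\A^2$ and $\A^3$ are null. Furthermore,
\[
\mathcal L=\partial_T+1+\A^lD_l+\mathbf C,
\]
where $\mathbf C$ is a null matrix which depends linearly on $S$.
\end{lemma}
\begin{proof}
We have $\A^l(Y\otimes Y')=\frac i2(J_lY\otimes Y'+Y\otimes J_lY')$. The Hermitian matrix $iJ_1$ has eigenvectors $\m,e_1,\m^*$ with eigenvalues $-1,0,1$. Hence $\A^1$ has the simple eigenvalues $0,\pm\frac12,\pm1$ on $\mathcal M$, and $\m\otimes\m$ belongs to $-1$. Other directions $\nu$ follow by rotation. Since $J_\alpha\m$ is a multiple of $e_1$, the matrices $\A^\alpha$ are null.

By the definition of $\mathcal L$,
\[
\mathbf Cw=-\A^\alpha[\bar G_\alpha-G_\alpha^0,w]+2(\tr S)w-3(Sw)^\circ .
\]
Take the unit vector $w=\m\otimes\m$. Then
\[
-[\bar G_\alpha-G^0_\alpha,w]=-(S\m)_\alpha(e_1\otimes\m+\m\otimes e_1),\qquad (J_\alpha e_1)\cdot\m^*=-i\m^*_\alpha,\qquad \m^*\cdot S\m=\tfrac12\tr S .
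\]
The first term of $\mathbf Cw$ thus contributes $-\m^*\cdot S\m$ to $\langle\mathbf Cw,w\rangle$, and the last contributes $-3\m^*\cdot S\m$. Therefore
\[
\langle\mathbf Cw,w\rangle=\big(-\tfrac12+2-\tfrac32\big)\tr S=0.\qedhere
\]
\end{proof}

We next construct the weights. Fix $o=(\zeta_o,y_o)$ and a large number $\Lambda$, and define
\begin{gather*}
\rho^2=e^{-2aT}+\chi,\qquad \Theta=\frac{\tanh(as)}{a}-\frac{e^{-2aT}}{2a},\\
\omega=\cosh(\zeta-\zeta_o)+\tfrac12e^{\zeta+\zeta_o}|P(s)(y-y_o)|^2,\qquad Q=e^{-\Lambda\Theta}\rho^{-2}\omega^{-2\delta}.
\end{gather*}
The function $\Theta$ is bounded, $\partial_T\Theta=\rho^2$, and $\chi\le\rho^2\le2$. From now on, constants $C$ are independent of $\Lambda$, while constants $C_\Lambda$ may depend on it. For a real function $\phi$, let $\A[\phi]$ denote the Hermitian matrix $(\partial_T\phi)I+(X_l\phi)\A^l$.

\begin{lemma}\label{lem:weights}
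We have
\begin{gather}
\A[\log Q]\le2\delta+4a-(\tfrac12\Lambda-C)\chi\Pi^\perp,\label{eq:w1}\\
\partial_T\log Q\le2a-(\Lambda-C)\rho^2,\qquad\partial_T\log(Q\rho^2)\le-(\Lambda-C)\rho^2 .\label{eq:w2}
\end{gather}
Also, $C_\Lambda^{-1}\le Q\rho^2e^{2\delta d(o,\cdot)}\le C_\Lambda$ and $|X_l\log Q|+|X_l\log\rho|\le C_\Lambda$.
\end{lemma}
\begin{proof}
Since $\A[s]=I+\A^1$, we have
\[
\A[\Theta]=e^{-2aT}+\chi(I+\A^1)\ge\tfrac12\chi\Pi^\perp .
\]
Since $|\chi'|\le2a\chi$, we have $\A[\log\rho^{-2}]\le4a$ and $\partial_T\log\rho^{-2}\le2a$.

To differentiate $\omega$, first freeze $P$ at its value at the point under consideration. Then $\omega$ is the hyperbolic cosine of the distance from $o$ in the hyperbolic metric $d\zeta^2+e^{2\zeta}|P\,dy|^2$, for which $X$ is orthonormal at that point. The corresponding part $\nu$ of the gradient of $\log\omega$ thus has $|\nu|\le1$. The rest comes from $P'=SP$ and equals $\phi\,ds$ with $|\phi|\le2|S|\le C\chi$. Hence
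\[
\A[\log\omega]=\nu_l\A^l+\phi\,(I+\A^1),\qquad\partial_T\log\omega=\phi .
\]
Adding these contributions gives \eqref{eq:w1}, \eqref{eq:w2} and the gradient bounds. Finally, $\omega$ is comparable to $\cosh d(o,\cdot)$ because $P$ and $P^{-1}$ are bounded.
\end{proof}

\section{Commutators}\label{sec:commutators}
Let $\mathcal L_0=\partial_T+\A^lD_l$. The next lemma shows that the null structure is present at every order.

\begin{lemma}\label{lem:commutators}
For $k\le N$, there are null matrices $\mathbf N_k$ with $|\mathbf N_k|\le C\chi$ such that
\begin{equation}\label{eq:comm}
\big|(\mathcal L_0+1)D^kw-D^k\mathcal Lw-\mathbf N_kD^kw\big|\le C\sum_{j<k}|D^jw| .
\end{equation}
For any tensor $Z$, we also have $|\partial_TD^kZ-D^k\partial_TZ|\le C\chi\sum_{j\le k}|D^jZ|$.
\end{lemma}
\begin{proof}
The last assertion follows from \eqref{eq:brackets} and \eqref{eq:coeff}, because the matrices $G^0_l$ are constant. By \eqref{eq:brackets}, the torsion of $D$ is
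\[
\operatorname{Tor}(X_1,X_\alpha)=S_{\alpha\beta}X_\beta,\qquad\operatorname{Tor}(X_2,X_3)=0,
\]
and its curvature is bounded with all derivatives. Let $Z$ be an $\mathcal M$-valued tensor. As $\A$ is parallel,
\[
(\mathcal L_0DZ-D\mathcal L_0Z)_j=[\partial_T,X_j]Z+\A^l(D^2_{lj}Z-D^2_{jl}Z).
\]
By the Ricci identity, $D^2_{lj}Z-D^2_{jl}Z$ equals $-D_{\operatorname{Tor}(X_l,X_j)}Z$ plus a curvature term. Up to terms of order zero in $Z$, we therefore find
\[
(\mathcal L_0DZ-D\mathcal L_0Z)_\alpha=-(I+\A^1)S_{\alpha\beta}D_\beta Z,\qquad
(\mathcal L_0DZ-D\mathcal L_0Z)_1=\A^\alpha S_{\alpha\beta}D_\beta Z .
\]
By Lemma~\ref{lem:algebra}, the right-hand sides together have the form $\mathbf N\,DZ$, with $\mathbf N$ null and linear in $S$.

We now argue by induction, starting from $\mathbf N_0=-\mathbf C$. We differentiate the identity of order $k-1$ and apply the formula above to $Z=D^{k-1}w$. The terms of order $k$ are $\mathbf ND^kw$ and $\mathbf N_{k-1}$ applied to $D^kw$, and both matrices are null. All other terms have lower order, and their coefficients are bounded with all derivatives.
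\end{proof}

\section{Linear Estimates}\label{sec:linear}
For a parameter $\lambda\in(0,1]$, we put
\[
\langle Z,Z'\rangle_N=\sum_{k\le N}\lambda^{2k}\langle D^kZ,D^kZ'\rangle,\qquad|Z|_N^2=\langle Z,Z\rangle_N .
\]
Integrals are taken over $\Sigma$ with respect to $d\mu$ at a fixed time. In this section we assume that the energies are finite. We justify this in Section~\ref{sec:bootstrap}.

\begin{proposition}\label{prop:weyl}
There is a choice of $\lambda$ such that, for all sufficiently large $\Lambda$,
\[
\frac d{dT}\int Q|w|_N^2\le-c\int Q|w|_N^2+2\re\int Q\langle\mathcal Lw,w\rangle_N .
\]
\end{proposition}
\begin{proof}
For $Z=D^kw$, we have
\[
\partial_T(Q|Z|^2)+D_l\big(Q\langle\A^lZ,Z\rangle\big)=Q\langle\A[\log Q]Z,Z\rangle+2Q\re\langle\mathcal L_0Z,Z\rangle .
\]
The divergence integrates to zero by \eqref{eq:div}. We multiply by $\lambda^{2k}$, sum over $k$, and use \eqref{eq:null}, \eqref{eq:w1} and \eqref{eq:comm}. Write $|w|_\perp^2=\sum_k\lambda^{2k}|\Pi^\perp D^kw|^2$. Apart from the term containing $\mathcal Lw$, the integrand is at most $Q$ times
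\[
(-2c+4a+C\lambda)|w|_N^2+C\chi|w|_N|w|_\perp-(\tfrac12\Lambda-C)\chi|w|_\perp^2,
\]
with $C$ independent of $\lambda$. Recall that $4a\le c/2$, and choose $\lambda$ with $C\lambda\le c/4$. The middle term is at most $\frac c4|w|_N^2+C\chi|w|_\perp^2$. The claim follows for large $\Lambda$.
\end{proof}

We fix this $\lambda$ and turn to the coupled system. The quantity $\psi$ is not damped, so it receives a weaker weight. Define
\begin{align*}
\mathcal E_o&=\int Q\Big(|w|_N^2+\frac c2|\kappa|_N^2+\rho^2|\psi|_N^2\Big),\\
\mathcal I_o&=\int Q\Big(|w|_N^2+|\kappa|_N^2+\rho^4|\psi|_N^2\Big),\\
\mathcal R_o&=2\re\int Q\Big(\langle\mathcal N_w,w\rangle_N+\frac c2\langle\mathcal N_\kappa,\kappa\rangle_N+\rho^2\langle\mathcal N_\psi,\psi\rangle_N\Big),
\end{align*}
where $\mathcal N_\psi=(\mathcal N_\varphi,\mathcal N_\xi)$.

\begin{proposition}\label{prop:energy}
If $\Lambda$ is sufficiently large, solutions of \eqref{eq:pert} satisfy
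\[
\frac{d\mathcal E_o}{dT}\le-\frac c8\,\mathcal I_o+\mathcal R_o .
\]
\end{proposition}
\begin{proof}
The nonlinear terms give exactly $\mathcal R_o$, so we omit them. We also drop the subscript $N$. Each linear term on the right of the equation for $w$ contains $\bar W$ or $\bar W'$. By \eqref{eq:coeff} and Proposition~\ref{prop:weyl},
\[
\frac d{dT}\int Q|w|^2\le\int Q\Big(-c|w|^2+C\rho^2|w|\big(|\psi|+|\kappa|\big)\Big).
\]
The other equations are ordinary differential equations in $T$. By \eqref{eq:w2} and the last part of Lemma~\ref{lem:commutators},
\begin{align*}
\partial_T(Q|\kappa|^2)&\le Q\Big((2a-2)|\kappa|^2-(\Lambda-C)\rho^2|\kappa|^2+2|w||\kappa|\Big)\\
&\le Q\Big(-\tfrac12|\kappa|^2-(\Lambda-C)\rho^2|\kappa|^2+|w|^2\Big),\\
\partial_T(Q\rho^2|\psi|^2)&\le Q\Big(-(\Lambda-C)\rho^4|\psi|^2+C\rho^2|\psi|\big(|w|+|\kappa|\big)\Big).
\end{align*}
Thus $d\mathcal E_o/dT$ is at most the integral of $Q$ times
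\[
-\frac c2|w|^2-\frac c4|\kappa|^2-(\Lambda-C)\Big(\frac c2\rho^2|\kappa|^2+\rho^4|\psi|^2\Big)+C\rho^2\big(|w||\kappa|+|w||\psi|+|\kappa||\psi|\big).
\]
Since $\rho^2\le2$, the last group of terms is at most $\frac c8(|w|^2+|\kappa|^2)+C(\rho^2|\kappa|^2+\rho^4|\psi|^2)$. It is absorbed when $\Lambda$ is large.
\end{proof}

We fix such a $\Lambda$, and we allow all later constants to depend on it.

\section{Bootstrap Assumptions}\label{sec:bootstrap}
Let $\|\U\|_{\rm ul}=\sup_q\|\U\|_{H^N(B_q)}$. We need only one bootstrap assumption, namely
\begin{equation}\label{eq:boot}
\|\U(T)\|_{\rm ul}\le\epsilon_1\qquad\text{for }0\le T\le T_* .
\end{equation}
The following bound is proved in Section~\ref{sec:nonlinear}.

\begin{proposition}\label{prop:nonlinear}
If \eqref{eq:boot} holds, then $|\mathcal R_o|\le C\epsilon_1\mathcal I_o$ on $[0,T_*]$ for every $o$.
\end{proposition}

We now deduce Theorem~\ref{thm:main} from it, starting with the reduced system.

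\begin{proposition}\label{prop:global}
Assume \eqref{eq:coeff}. If $\U(0)$ is smooth and $\sup_o\|\U(0)\|_{N,o}$ is sufficiently small, then \eqref{eq:pert} has a smooth solution for all $T\ge0$. For all $T$ and $o$,
\begin{equation}\label{eq:global}
\|\psi(T)\|_{H^N(B_o)}+\rho(T,o)^{-1}\|(\kappa,w)(T)\|_{H^N(B_o)}\le C\|\U(0)\|_{N,o}.
\end{equation}
\end{proposition}
\begin{proof}
Consider a smooth solution satisfying \eqref{eq:boot}. We first check that $\mathcal E_o$ is finite. Replace $Q$ by $Q(1+\omega/R)^{-3}$. This weight is integrable on $\Sigma$, and its logarithmic derivatives are bounded uniformly in $R\ge1$. The computations of Sections~\ref{sec:linear} and \ref{sec:nonlinear} then bound the derivative of the modified energy by $C$ times that energy, uniformly in $R$. Letting $R\to\infty$ shows that $\mathcal E_o$ is bounded on $[0,T_*]$. This also justifies the integrations by parts, since the fluxes involve at most $N$ derivatives.

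If $\epsilon_1$ is small, Propositions~\ref{prop:energy} and \ref{prop:nonlinear} show that $\mathcal E_o$ is nonincreasing. At $T=0$ we have $1\le\rho^2\le2$, so $\mathcal E_o(0)\le C\|\U(0)\|_{N,o}^2$ by Lemma~\ref{lem:weights}. On $B_o$, the weight $Q$ is comparable to $\rho(T,o)^{-2}$. This proves \eqref{eq:global} on $[0,T_*]$. In particular, $\|\U(T)\|_{\rm ul}\le C_0\sup_o\|\U(0)\|_{N,o}$, with $C_0$ independent of $T_*$.

The system is symmetric hyperbolic and has the solution $0$. Its coefficients are uniformly smooth in the charts given by the isometries $(\zeta,y)\mapsto(\zeta+\zeta_q,\,y_q+e^{-\zeta_q}y)$ of $h$. Since $N>5/2$, the local theory \cite{Ka} and finite speed of propagation give a constant $C_1$ with the following property. If $\U(T_0)$ is smooth and $\|\U(T_0)\|_{\rm ul}$ is small, then a smooth solution exists on $[T_0,T_0+1]$ and satisfies $\|\U\|_{\rm ul}\le C_1\|\U(T_0)\|_{\rm ul}$. We require $C_0C_1\sup_o\|\U(0)\|_{N,o}\le\epsilon_1$. Then \eqref{eq:boot} extends from $T_*$ to $T_*+1$, and the result follows by induction.
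\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:decay}]
Let $\epsilon=\sup_o\mathcal D(o)$. The reduced data are smooth functions of two derivatives of $\gamma_0$ and one derivative of $k_0$. As $H^N$ is an algebra on each unit ball, we have $\|\U(0)\|_{N,o}\le C\mathcal D(o)$. Proposition~\ref{prop:global} gives a global solution with $|\varphi|\le C\epsilon$. Hence $f$ is a frame, and $\gamma$ is uniformly equivalent to $h$. Lemma~\ref{lem:geometric} applies with $F=T+\epsilon'\log\cosh d(o,\cdot)$ for a small constant $\epsilon'$. Thus $g$ is a vacuum development of the data.

The estimate \eqref{eq:main1} follows from \eqref{eq:global}. The $(1,1)$-tensors $K-\bar K$ and $W-\bar W$ differ from $\kappa$ and $w$ only through the change of frame $I+\varphi$. This contributes terms bounded in $H^N(B_o)$ by $C\chi\|\varphi\|_{H^N(B_o)}$. Since $\chi\le C\rho$ and $\rho\le C(\tau^{-a}+\min\{u,u^{-1}\}^a)$, we obtain \eqref{eq:main2}.

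Corollary~\ref{cor:decay} follows from these estimates and Sobolev embedding. Indeed, $e^\zeta=(u/V)^{1/2}$. Moreover, $s\ge T$ where $\zeta\ge0$, and $|s|+|\zeta|\ge T$ everywhere.

We next prove completeness. Write the tangent of a future causal geodesic as $\dot\tau(\partial_\tau+\nu_i\mathsf e_i)$, where $|\nu|\le1$, and let $\nu_\perp=(\nu_2,\nu_3)$. The slices are complete and uniformly equivalent, so $T\to\infty$ along an inextendible geodesic. The geodesic equation gives
\[
\frac d{dT}\log\dot\tau=-K_{ij}\nu_i\nu_j\le C\chi|\nu_\perp|^2+C\epsilon,
\]
while
\[
\frac{ds}{dT}=1+\nu_1+\nu_i\varphi_{i1}\ge\frac12|\nu_\perp|^2-C\epsilon .
\]
Therefore $\frac d{dT}\log\dot\tau\le C\chi(s)\frac{ds}{dT}+C\epsilon$. The primitive of $\chi$ is bounded, so $\dot\tau\,\tau^{-C\epsilon}$ is bounded along the geodesic. Its affine length $\int d\tau/\dot\tau$ is thus infinite. A future complete development cannot be extended to the future, so ours is maximal.

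Finally, $\|K-I\|_{H^N(B_o)}+\|W\|_{H^N(B_o)}\le C\rho(T,o)$, and $\int_0^\infty\rho(T,o)\,dT\le C$. By \eqref{eq:reduced}, $f$ and $G$ converge in $H^N_{\rm loc}$. The limit of $\gamma$ is equivalent to $h$. Passing to the limit in the real part of \eqref{eq:gauss} shows that its Ricci tensor is $-2$ times the metric.
\end{proof}

\section{Control of Nonlinear Error Terms}\label{sec:nonlinear}
We now prove Proposition~\ref{prop:nonlinear}. The essential point is that every term in \eqref{eq:nonlinear} contains one of the damped quantities $\kappa$ and $w$.

Cover $\Sigma$ by unit balls with bounded overlap. By Lemma~\ref{lem:weights}, the weights $Q$ and $\rho$ are comparable to constants $Q_B$ and $\rho_B$ on each ball $B$. Writing $\|\cdot\|_B$ for the norm of $H^N(B)$, we have
\[
\sum_BQ_B\big(\|w\|_B^2+\|\kappa\|_B^2+\rho_B^4\|\psi\|_B^2\big)\le C\mathcal I_o .
\]
The space $H^N(B)$ is an algebra and embeds in $C^1(B)$. By \eqref{eq:boot}, we have $\|\mathcal N_\psi\|_B+\|\mathcal N_\kappa\|_B\le C\epsilon_1\|\kappa\|_B$. These terms contribute at most
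\[
C\epsilon_1\sum_BQ_B\big(\|\kappa\|_B^2+\|\kappa\|_B\,\rho_B^2\|\psi\|_B\big)\le C\epsilon_1\mathcal I_o .
\]
The last three terms of $\mathcal N_w$ have norm at most $C\epsilon_1\|w\|_B$, so they obey the same bound.

It remains to treat the quasilinear term. For $k\le N$, the difference
\[
D^k(\varphi_{lj}\A^lX_jw)-\varphi_{lj}\A^lX_jD^kw
\]
is a sum, with bounded coefficients, of products of a derivative of $\varphi$ and a derivative of $w$. Each factor has order at most $N$, and the total order is at most $N+1$. Since $N-1>3/2$, the Sobolev product rule bounds its $L^2(B)$ norm by $C\|\varphi\|_B\|w\|_B\le C\epsilon_1\|w\|_B$. For the principal part, we use that $\varphi$ is real and $\A^l$ is Hermitian. With $Z=D^kw$,
\[
\Big|2\re\int Q\langle\varphi_{lj}\A^lX_jZ,Z\rangle\Big|=\Big|\int\operatorname{div}_\mu(Q\varphi_{lj}X_j)\langle\A^lZ,Z\rangle\Big|\le C\epsilon_1\int Q|Z|^2 .
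\]
Here we used $\|\varphi\|_{C^1}\le C\epsilon_1$ and $|X_j\log Q|\le C$. This proves Proposition~\ref{prop:nonlinear}, and with it Theorem~\ref{thm:main}.\qed

\section{Focusing Waves}\label{sec:focus}
We prove Theorem~\ref{thm:focus} by modifying the coefficients outside the region of interest. Multiply $S$ and $\bar W$ by a smooth function of $u$ which equals $1$ for $u\le U'$ and vanishes beyond some value less than $u_f$. Redefine $P$ for $u\ge U'$ by $P'=SP$, and define $X$ and $\bar G$ as before. The new coefficients satisfy \eqref{eq:coeff}, say with $b=1/2$.

Choose $U''\in(U,U')$. Multiply the reduced data $\U(0)$ by a smooth function of $\zeta$ which equals $1$ for $e^\zeta\le U''$ and vanishes near $\{e^\zeta\ge U'\}$. Proposition~\ref{prop:global} gives a global solution of the modified system \eqref{eq:pert}, and \eqref{eq:global} holds with $C\mathcal D(o)$ on the right. In $\{u<U'\}$, this solution yields a solution of \eqref{eq:reduced}. We must show that it is geometric in a region containing $\{u\le U\}$. Let
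\[
\ell=\log(U''/U),\qquad F_0=s-\ell e^{-\eta T},\qquad\Omega=\{T\ge0,\ F_0<\log U\}.
\]
Then $\{T\ge0,\ u\le U\}\subset\Omega\subset\{u<U''\}$, and the data on $\Omega\cap\{T=0\}$ are unchanged. In $\Omega$ we have $e^\zeta\le U''e^{-T}$, so \eqref{eq:decay} and \eqref{eq:global} give $|\varphi|\le C\epsilon e^{-\eta T}$. For small $\epsilon$, it follows that
\[
\Big(\sum_i(f_iF_0)^2\Big)^{1/2}\le1+C\epsilon e^{-\eta T}<1+\ell\eta e^{-\eta T}=\partial_TF_0 .
\]
Thus $F_0$ has timelike gradient in $\Omega$. Lemma~\ref{lem:geometric} applies with
\[
F=T+\epsilon'\log\cosh d(o,\cdot)+(\log U-F_0)^{-1},
\]
so $\Omega$ is a vacuum development of the data on $\Omega\cap\{T=0\}$. The estimates follow from \eqref{eq:global} exactly as in Section~\ref{sec:bootstrap}.\qed

\section{Initial Data}\label{sec:data}
We show that every suitable solution of the linearized constraints gives rise to data for our theorems. Let $\Sigma'=\Sigma$ if Condition~\ref{cond} holds, or let $\Sigma'=\Sigma\cap\{e^\zeta<U'\}$ in the setting of Theorem~\ref{thm:focus}. Put $H^m_\eta=(1+e^{-\zeta})^{-\eta}H^m(\Sigma')$. If $\eta\le\delta$, a perturbation of norm $\epsilon$ in $H^{N+2}_\eta$ satisfies \eqref{eq:decay} up to a constant, because $d(o,\cdot)\ge|\zeta-\zeta_o|$.

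\begin{proposition}\label{prop:data}
Let $\eta\ge0$ be sufficiently small. Let $z\in H_\eta^{N+2}$ be a smooth solution of the constraint equations linearized at $(\bar\gamma_0,\bar k_0)$. Then for small $t$ there are smooth vacuum data on $\Sigma'$ of the form $(\bar\gamma_0,\bar k_0)+tz+O(t^2)$, with the error measured in $H^{N+2}_\eta$.
\end{proposition}

For instance, $z$ may be the data of any compactly supported linearized gravitational wave in the flat region ahead of a sandwich wave. The scheme of the proof goes back to Fischer--Marsden \cite{FM}; see also \cite{CS}. What has to be proved here is the coercivity estimate \eqref{eq:coercive}.

\begin{proof}
We work at $T=0$, where $s=\zeta$, and we drop the bars and the subscript $0$. The constraint map
\[
\Phi(\gamma,k)=\big(R_\gamma-|k|^2+(\tr k)^2,\ 2(\operatorname{div}k-d\tr k)\big)
\]
is smooth from small perturbations in $H_\eta^{N+2}$ to $H^N_\eta\times H^{N+1}_\eta$. Let $L$ be its derivative at the background. For a function $n$ and a vector field $Y$, set
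\[
\mathcal A=\pounds_Y\gamma+2nk,\qquad\mathcal B=\pounds_Yk+\nabla^2n-n\big(\Ric+(\tr k)k-2k^2\big),
\]
where $\pounds$ is the Lie derivative. The formal adjoint $L^*(n,Y)$ has the components $\mathcal B-(\tr\mathcal B)\gamma+k*\mathcal A$ and $(\tr\mathcal A)\gamma-\mathcal A$, where $*$ denotes a sum of contractions \cite{Mo}. Hence its $L^2(d\mu)$ norm is comparable to $\mathcal F=\|\mathcal A\|+\|\mathcal B\|$. We claim that for $(n,Y)$ smooth and compactly supported in $\Sigma'$,
\begin{equation}\label{eq:coercive}
\|n\|_{H^2}+\|Y\|_{H^1}\le C\mathcal F .
\end{equation}

In the frame $X$, we have $k=\operatorname{diag}(1,\sigma)$. By \eqref{eq:riccati} and $\tr H=0$, we have $\tr\sigma'=\tr\sigma-|\sigma|^2$, and so $\Ric_{11}=-\tr\sigma$. Direct computation gives
\begin{gather}
\mathcal A_{11}=2(\partial_\zeta Y_1+n),\qquad\mathcal B_{11}-\mathcal A_{11}=\partial_\zeta^2n-n,\label{eq:k1}\\
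\mathcal A_{1\alpha}=\partial_\zeta Y_\alpha-\sigma_{\alpha\beta}Y_\beta+X_\alpha Y_1,\qquad\mathcal A_{\alpha\beta}=X_\alpha Y_\beta+X_\beta Y_\alpha+2\sigma_{\alpha\beta}(n+Y_1).\label{eq:k2}
\end{gather}
The Hamiltonian constraint gives $\tr\mathcal B-\langle k,\mathcal A\rangle=\Delta n-|k|^2n+Y(\tr k)$, that is,
\begin{equation}\label{eq:k3}
\tr\mathcal B-\langle k,\mathcal A\rangle=(\partial_\zeta^2n-n)+X_\alpha X_\alpha n+(\tr\sigma)(\partial_\zeta n+Y_1)-|\sigma|^2(n+Y_1).
\end{equation}
Since $d\mu=e^{2\zeta}d\zeta\,dy$, compactly supported functions $\phi$ satisfy
\begin{equation}\label{eq:hardy}
\int(\partial_\zeta\phi-r\phi)\phi\,d\mu=-(1+r)\|\phi\|^2\qquad(r\in\R).
\end{equation}
We apply this to $\phi=\partial_\zeta n+n$ with $r=1$, and to $\phi=\partial_\zeta n+Y_1$ with $r=0$. By \eqref{eq:k1},
\[
\|\partial_\zeta n+n\|+\|\partial_\zeta n+Y_1\|+\|n-Y_1\|\le C\mathcal F .
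\]
Now \eqref{eq:k3} gives $\|X_\alpha X_\alpha n-2|\sigma|^2n\|\le C\mathcal F$. Pairing with $n$, we get $\||\sigma|n\|^2\le C\mathcal F\|n\|$. Outside a bounded range of $\zeta$, we have $|\sigma|\ge1$ on $\Sigma'$. Inside that range, we integrate $\partial_\zeta n+n$ in $\zeta$. This gives $\|n\|\le C\||\sigma|n\|+C\mathcal F$, and therefore $\|n\|+\|Y_1\|\le C\mathcal F$.

Korn's inequality on the flat planes $\{\zeta=\text{const}\}$ and the second formula in \eqref{eq:k2} give $\|X_\alpha Y_\beta\|\le C\mathcal F$. By the first formula in \eqref{eq:k2}, the vector $\tilde Y=P^{-1}(Y_2,Y_3)$ satisfies
\[
\partial_\zeta\tilde Y_\beta-\tilde Y_\beta=(P^{-1})_{\beta\alpha}(\mathcal A_{1\alpha}-X_\alpha Y_1).
\]
We pair this with $\tilde Y$, use \eqref{eq:hardy}, and move $X_\alpha$ from $Y_1$ onto $\tilde Y$. The result is $\|\tilde Y\|^2\le C\mathcal F\|\tilde Y\|+C\mathcal F^2$. Thus $\|n\|+\|Y\|\le C\mathcal F$. The Ricci curvature is bounded, so Korn's inequality on $\Sigma'$ bounds $\|\nabla Y\|$. The definition of $\mathcal B$ then bounds $\|\nabla^2n\|$. This proves \eqref{eq:coercive}.

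By the Lax--Milgram lemma, $LL^*$ is an isomorphism from $H^2_0\times H^1_0$ onto its dual. It is a strongly elliptic system in the sense of Douglis--Nirenberg, with orders $\left(\begin{smallmatrix}4&3\\3&2\end{smallmatrix}\right)$. The interior and Dirichlet estimates of \cite{ADN} hold uniformly on unit balls. Summing them shows that
\[
LL^*:(H^{N+4}\times H^{N+3})\cap(H^2_0\times H^1_0)\longrightarrow H^N\times H^{N+1}
\]
is an isomorphism. Conjugation by $(1+e^{-\zeta})^\eta$ changes this operator by $O(\eta)$, so the same holds in the weighted spaces for small $\eta$. The implicit function theorem now solves
\[
\Phi\big((\gamma,k)+tz+L^*Z\big)=0
\]
for $Z=Z(t)$, and $Z(t)=O(t^2)$ because $Lz=0$. For small $t$ this is a nonlinear elliptic system for $Z$ with smooth coefficients, so $Z$ is smooth by interior regularity \cite{ADN}.
\end{proof}

\section{Related Directions}\label{sec:related}
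The size of the data in Theorem~\ref{thm:focus} depends on $U$, and we prove nothing at the focal plane itself. It is natural to ask whether generic perturbations turn this Cauchy horizon into a singularity, as happens for colliding plane waves \cite{KP,Yu}.

Our results concern the future of a hyperboloid. One could also perturb the wave outside the light cone. The long range field of a mass then deflects the incoming wave at every impact parameter, and we do not know what the asymptotic state should be.

We have assumed that $u^2H$ tends to zero. Profiles with $|H|$ of size $u^{-2}$ include spatially homogeneous cosmologies of Bianchi class B. Lemmas~\ref{lem:algebra} and \ref{lem:commutators} have direct analogues for them, but the weight $\Theta$ would be unbounded, and a gauge which damps $\psi$ seems to be needed.

Finally, we have not tried to optimize the exponent $a$. The linear decay on hyperbolic space suggests that every rate less than $1$ can be reached for sandwich waves and rapidly decaying data.

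\begin{thebibliography}{99}
\bibitem{AW} L. Abbrescia and W. W. Y. Wong. Global nearly-plane-symmetric solutions to the membrane equation. \emph{Forum Math. Pi} 8 (2020), e13.
\bibitem{ADN} S. Agmon, A. Douglis and L. Nirenberg. Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II. \emph{Comm. Pure Appl. Math.} 17 (1964), 35--92.
\bibitem{Al} S. Alinhac. The null condition for quasilinear wave equations in two space dimensions I. \emph{Invent. Math.} 145 (2001), 597--618.
\bibitem{AZ} J. Anderson and S. Zbarsky. Stability and instability of traveling wave solutions to nonlinear wave equations. arXiv:2008.05006.
\bibitem{AM} L. Andersson and V. Moncrief. Future complete vacuum spacetimes. In \emph{The Einstein Equations and the Large Scale Behavior of Gravitational Fields}, Birkh\"auser, 2004.
\bibitem{CB} Y. Choquet-Bruhat and R. Geroch. Global aspects of the Cauchy problem in general relativity. \emph{Comm. Math. Phys.} 14 (1969), 329--335.
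\bibitem{CK} D. Christodoulou and S. Klainerman. \emph{The Global Nonlinear Stability of the Minkowski Space}. Princeton University Press, 1993.
\bibitem{CS} J. Corvino and R. Schoen. On the asymptotics for the vacuum Einstein constraint equations. \emph{J. Differential Geom.} 73 (2006), 185--217.
\bibitem{FM} A. Fischer and J. Marsden. Linearization stability of the Einstein equations. \emph{Bull. Amer. Math. Soc.} 79 (1973), 997--1003.
\bibitem{Fr86} H. Friedrich. On the existence of $n$-geodesically complete or future complete solutions of Einstein's field equations with smooth asymptotic structure. \emph{Comm. Math. Phys.} 107 (1986), 587--609.
\bibitem{Fr96} H. Friedrich. Hyperbolic reductions for Einstein's equations. \emph{Classical Quantum Gravity} 13 (1996), 1451--1469.
\bibitem{Ha} A. I. Harte. Tails of plane wave spacetimes: wave-wave scattering in general relativity. arXiv:1309.5020.
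\bibitem{Ka} T. Kato. The Cauchy problem for quasi-linear symmetric hyperbolic systems. \emph{Arch. Rational Mech. Anal.} 58 (1975), 181--205.
\bibitem{KP} K. A. Khan and R. Penrose. Scattering of two impulsive gravitational plane waves. \emph{Nature} 229 (1971), 185--186.
\bibitem{LR} H. Lindblad and I. Rodnianski. The global stability of Minkowski space-time in harmonic gauge. \emph{Ann. of Math.} 171 (2010), 1401--1477.
\bibitem{LZ} J. Liu and Y. Zhou. Uniqueness and stability of traveling waves to the time-like extremal hypersurface in Minkowski space. Preprint, 2019.
\bibitem{LO} J. Luk and S.-J. Oh. Global nonlinear stability of large dispersive solutions to the Einstein equations. arXiv:2108.13379.
\bibitem{MB} R. Maartens and B. A. Bassett. Gravito-electromagnetism. \emph{Classical Quantum Gravity} 15 (1998), 705--717.
\bibitem{Mo} V. Moncrief. Spacetime symmetries and linearization stability of the Einstein equations I. \emph{J. Math. Phys.} 16 (1975), 493--498.
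\bibitem{Pe} R. Penrose. A remarkable property of plane waves in general relativity. \emph{Rev. Mod. Phys.} 37 (1965), 215--220.
\bibitem{WY} J. Wang and W. Yuan. Global stability of the open Milne spacetime. arXiv:2307.04405.
\bibitem{Yu} U. Yurtsever. \emph{Singularities and Horizons in the Collisions of Gravitational Waves}. Ph.D. thesis, California Institute of Technology, 1989.
\end{thebibliography}
\end{document}
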